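# Strong unique continuation for area-minimizing currents at singular cones of arbitrary multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an area-minimizing integral current of any codimension which has infinite order of contact with a tangent cone coincides with that cone near the vertex. The cone is required to be a Lipschitz retract and to satisfy a Hardy-type minimality inequality along its singular rays. Its multiplicities are arbitrary, so the current may branch. The result covers all cones with smooth link, all multiples of cylinders over strictly stable and strictly minimizing hypercones in any ambient dimension, and a family of determinantal varieties whose singular sets have arbitrarily many strata. In fact, we show that any power rate of convergence to such a cone forces a doubling inequality.

**Contents.** 1. Introduction · 2. Setup and preliminary results · 3. Non-concentration of the excess · 4. The Carleman estimate · 5. Admissible cones

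## 1. Introduction

By Aronszajn's theorem [Ar], two smooth minimal submanifolds with infinite order of contact at a point agree near that point. At a singular point of an area-minimizing current, the corresponding question is whether the current can approach its tangent cone faster than every power of the radius without being equal to it.

There are two difficulties. Near the singular rays of the cone, the current may have a different topology from the cone. Moreover, if the cone has higher multiplicity and the codimension is at least two, the current may branch, and then it is not a single-valued graph even over the regular part. Székelyhidi [Sz] overcame the first difficulty for certain multiplicity one hypercones, and Brena & Decio [BD] overcame the second when the model surface is smooth. In this article we treat both at once.

We work under the following assumption, and refer to [Fe2] for the theory of currents.

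**Assumption 1.0.** Let $m\ge2$ and $n\ge1$. $T$ is an $m$-dimensional area-minimizing integral current in $\mathbf B_1\subset\mathbb R^{m+n}$, without boundary in $\mathbf B_1$ and with $0\in\operatorname{spt}T$. The current $\mathbf C$ is one of the tangent cones of $T$ at $0$.

Let $K:=\operatorname{spt}\mathbf C$. Let $M$ be the set of nonzero points near which $K$ is a smooth embedded submanifold, and let $Z:=K\setminus M$. The multiplicity of $\mathbf C$ is locally constant on $M$, and we place no restriction on it. Let $Y$ be the union of $Z$ with the set of points having more than one nearest point in $K$. We put
$$d:=\operatorname{dist}(\cdot,K),\qquad \rho:=\max\{d,\operatorname{dist}(\cdot,Y)\},\qquad w:=\frac{d^2}{\rho^2},$$
with $w:=0$ on $Z$. The function $\rho$ is a regularity scale for $K$. It is $1$-Lipschitz and $1$-homogeneous, it vanishes exactly on $Z$, and $d\le\rho\le|x|$. Finally, we set
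$$H(r):=\int_{\mathbf B_r}d^2\,d\|T\|.$$

**Definition 1.1.** An area-minimizing cone $\mathbf C$ is *admissible* if the following hold.

**(A1)** There is a Lipschitz retraction of $\mathbb R^{m+n}$ onto $K$.

**(A2)** For every $z\in Z\setminus\{0\}$ there are $c\in(0,1)$ and an open ball $B\ni z$ such that
$$\int_B(1-c\,w)\,d\|\mathbf C+S\|\ \ge\ \|\mathbf C\|(B)\tag{1.1}$$
for every integral $m$-cycle $S$ with compact support in $B$.

On small normal graphs, (1.1) becomes a Hardy inequality with weight $\rho^{-2}$ for the second variation. It is not required at the vertex. Our main result is the following.

**Theorem 1.2.** *Let $T$ and $\mathbf C$ be as in Assumption 1.0, with $\mathbf C$ admissible. If $H(r)=O(r^N)$ as $r\downarrow0$ for every $N$, then $T=\mathbf C$ in a neighborhood of $0$.*

We deduce it from a stronger statement, in which any power rate of convergence is allowed.

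**Theorem 1.3.** *Let $T$ and $\mathbf C$ be as in Assumption 1.0, with $\mathbf C$ admissible. Suppose that $H(r)=O(r^{m+2+\alpha})$ for some $\alpha>0$. Then either $T=\mathbf C$ in a neighborhood of $0$, or there is a constant $C_T$ such that*
$$0<H(2r)\le C_T\,H(r)\qquad\text{for all sufficiently small }r>0.\tag{1.2}$$

The next result provides admissible cones.

**Theorem 1.4.** *The following cones are admissible.*

* **(a)** *Every area-minimizing cone with smooth link, whatever its multiplicities.*
* **(b)** *$Q\,\mathbf C_0\times\mathbb R^l\times\{0\}\subset\mathbb R^{k+1}\times\mathbb R^l\times\mathbb R^j$, for all $Q\ge1$ and $l,j\ge0$. Here $\mathbf C_0\subset\mathbb R^{k+1}$ is any multiplicity one hypercone with smooth link which is strictly stable [CHS] and strictly minimizing [HS].*
* **(c)** *Every positive multiple of the variety of real $p\times q$ matrices of rank at most $r$, where $1\le r<p\le q$, $p+q$ is even and $p+q-2r\ge6$.*
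* **(d)** *$\big(\sum_iQ_i[\![P_i]\!]\big)\times\mathbb R^l$, where the $P_i$ are mutually orthogonal $k$-planes, $k\ge3$, and $Q_i\ge1$.*

**Remark 1.5.** Branching does occur at such points, with arbitrarily high finite order of contact. For odd $k\ge3$, the complex surface $\{z_1^2+z_2^2+z_3^2=0,\ z_4^2=z_1^k\}\subset\mathbb C^4$ is a branched double cover of a quadric cone with smooth link, and it approaches that cone with order $k/2$.

**Remark 1.6.** Theorem 1.2 does not cover every area-minimizing cone. For instance, (A2) fails for two planes of dimension $m\ge3$ meeting in codimension two, because there is no Hardy inequality in $\mathbb R^2$. We do not know whether the conclusion holds for those cones.

### 1.1. Previous literature

Unique continuation entered the theory of area-minimizing currents through Almgren's frequency function. It rules out infinite order of contact between the sheets of the current at a flat singular point, see [Alm, DS3], and [KW] for recent refinements. Brena & Decio [BD] proved that an area-minimizing current with infinite order of contact with a smooth minimal submanifold is locally supported in it. For a plane, their theorem is a special case of ours.

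Székelyhidi [Sz] proved strong unique continuation for stationary hypersurfaces with multiplicity one tangent cone $\mathbf C_0\times\mathbb R$, where $\mathbf C_0$ is as in Theorem 1.4(b). He combines a quantitative three-annulus lemma for Jacobi fields with barriers built from the Hardt–Simon foliation. For area-minimizers, his theorem is the case $Q=l=1$, $j=0$ of Theorems 1.2 and 1.4(b). As he observes, Simon's examples [Si] show that the statement fails if the Euclidean metric is replaced by a smooth perturbation; see also [Li]. To our knowledge, no such theorem was available at singular cones in the presence of branching.

Quantitative minimality inequalities close to (1.1) were proved for Lawson cones by De Philippis & Maggi [DPM]. Niu [Ni] recently showed that such an inequality characterizes the strictly stable and strictly minimizing hypercones with smooth link. We use his theorem for Theorem 1.4(b) only. Parts (c) and (d) are quantitative versions of constructions of Kerckhove & Lawlor [KL] and Lawlor [La].

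### 1.2. Overview of the proof

The proof has two parts, and neither uses barriers or a graphical representation of $T$ over $\mathbf C$.

In the first part we compare $T$ and $\mathbf C$ with each other by sliding $T$ along the retraction. Condition (A2) and Widman's hole-filling argument [Wi] give a Caccioppoli inequality which holds across $Z$. A second hole-filling, in the variable $\rho$, shows that the excess in $\{\rho<\delta\}$ decays like a power of $\delta$. Away from $Z$, Almgren's strong approximation theorem shows that superquadratic terms in the tilt are negligible.

In the second part we test the first variation of $T$ with a single vector field, which combines Almgren's inner and outer variations with a convexified Carleman weight. The integrand is a perfect square, plus a positive multiple of $d^2$, plus errors controlled by the first part. The resulting estimate with parameter $\tau$ holds only where $d$ is bounded by a negative power of $\tau$. We show that either it yields (1.2), or it allows us to double $\tau$ at a summable cost in the radius. The idea of playing a power gain against polynomial losses in the frequency is taken from [Sz].

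Section 2 fixes the notation. Sections 3 and 4 contain the two parts just described, and Section 5 proves Theorem 1.4.

## 2. Setup and preliminary results

In Sections 2–4 the cone $\mathbf C$ is admissible, and constants depend only on $\mathbf C$ unless otherwise indicated. By Almgren's regularity theorem [Alm, DS3], $\mathcal H^m(Z)=0$.

### 2.1. The retraction

On the open set $\{d<\rho/4\}$, each $x$ has a unique nearest point $\mathbf p(x)\in K$, and it lies in $M$. Set $\nu(x):=x-\mathbf p(x)$. Let $P$ be the orthogonal projection onto $T_{\mathbf p(x)}M$, and let $A$ be the shape operator of $M$ at $\mathbf p(x)$ in the direction $\nu(x)$. By [Fe1, Theorem 4.8],
$$\operatorname{dist}(z-y,T_yM)\le\frac{|z-y|^2}{2\rho(y)}\qquad\text{for all }y\in M,\ z\in K.\tag{2.1}$$
Hence $\|A\|\le\frac43\sqrt w\le\frac13$, and $\mathbf p$ is smooth. Since $M$ is a minimal cone,
$$D\mathbf p=(I-A)^{-1}P,\qquad\operatorname{tr}A=0,\qquad A\,\mathbf p=0.\tag{2.2}$$

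Let $\Pi_0$ be the retraction in (A1). Replacing it with $|x|\,\Pi_0(x/|x|)$, we may assume that it is $1$-homogeneous. Choose a smooth $\vartheta$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac15,\infty)$, and define
$$\Pi(x):=\Pi_0\big(x-\vartheta(d/\rho)\,\nu(x)\big),\qquad U:=\{d<\rho/8\}.$$
Then $\Pi$ is a $1$-homogeneous retraction onto $K$, and for some $L\ge1$,
$$\operatorname{Lip}\Pi\le L,\qquad|\Pi(x)-x|\le L\,d(x),\qquad\Pi=\mathbf p\ \text{ on }U.$$

### 2.2. Normalization

If $x\in\operatorname{spt}T$, the monotonicity formula in $\mathbf B_{d(x)/2}(x)$ gives
$$d(x)^{m+2}\le C\int_{\mathbf B_{d(x)/2}(x)}d^2\,d\|T\|\le C\,H(2|x|).\tag{2.3}$$
Under the hypothesis of Theorem 1.3 we therefore have
$$d(x)=O\big(|x|^{1+\alpha/(m+2)}\big)\qquad\text{on }\operatorname{spt}T.\tag{2.4}$$
After a dilation we may thus assume the following, for a small constant $\varepsilon_0\le\frac1{4L}$.

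**Assumption 2.1.** $T$ is area-minimizing and without boundary in $\mathbf B_6$, and $\mathbf C$ is a tangent cone of $T$ at $0$. Moreover, $\|T\|(\mathbf B_6)\le2\|\mathbf C\|(\mathbf B_6)$ and $d(x)\le\varepsilon_0|x|$ on $\operatorname{spt}T$.

This assumption is preserved by further blow-ups at $0$. It implies that $\|T\|(\mathbf B_s(x))\le Cs^m$ for $x\in\mathbf B_4$ and $s\le1$, and that $\frac34|x|\le|\Pi(x)|\le\frac54|x|$ on $\operatorname{spt}T$.

The current $\Pi_\sharp T$ is supported in $K$ and has no boundary in $\mathbf B_3$. By the constancy theorem, it has constant multiplicity on each component of $M\cap\mathbf B_3$. Since $\Pi$ is homogeneous, passing to the limit along the blow-up sequence which produces $\mathbf C$ identifies these multiplicities. Hence
$$\Pi_\sharp T=\mathbf C\qquad\text{in }\mathbf B_3.\tag{2.5}$$
Let $J$ be the signed Jacobian of $\Pi$ along $T$, relative to the orientations $\vec T$ and $\vec{\mathbf C}$, with $J:=0$ on $\Pi^{-1}(Z)$. Then $|J|\le L^m$, and for bounded Borel functions $\varphi$ supported in $\mathbf B_3$,
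$$\int(\varphi\circ\Pi)\,J\,d\|T\|=\int\varphi\,d\|\mathbf C\|.\tag{2.6}$$

### 2.3. The excess density

On $U$ put $\theta:=|\vec T-\vec{\mathbf C}\circ\mathbf p|$. We define $\|T\|$-almost everywhere
$$e:=\theta^2+w\quad\text{on }U,\qquad e:=1\quad\text{outside }U.$$
Thus $e\le5$ and $d^2\le e\rho^2$. We introduce two measures on $K$:
$$\mathbf e(E):=\int_{\Pi^{-1}(E)}e\,d\|T\|,\qquad\mathbf h(E):=\int_{\Pi^{-1}(E)}d^2\,d\|T\|.$$
The superscripts $\top$ and $\perp$ denote the projections onto the approximate tangent and normal spaces of $T$. On $U$, we have $|v^\perp|\le C\theta|v|$ if $v$ is tangent to $M$ at $\mathbf p(x)$, and $|v^\top|\le C\theta|v|$ if $v$ is normal to $M$ there.

**Lemma 2.2.** *At $\|T\|$-almost every point,*
$$|1-J|\le Ce,\qquad e\le2(1-J)+Cw.\tag{2.7}$$
*At $\|T\|$-almost every point of $U$,*
$$\operatorname{div}_T\nu=2(1-J)+O(e^{3/2}),\qquad\operatorname{div}_T\nu\ge-Cw.\tag{2.8}$$

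*Proof.* Outside $U\cup Z$ we have $e=1$ and $w\ge1/64$, so (2.7) is clear there. On $U$, (2.2) gives
$$J=\frac{1-\theta^2/2}{\det(I-A)}=\Big(1-\frac{\theta^2}2\Big)\Big(1+\frac{|A|^2}2+O(w^{3/2})\Big).$$
This proves (2.7), and also that $2(1-J)=\theta^2-|A|^2+O(e^{3/2})$.

Let $\Gamma\ge0$ be the symmetric endomorphism of $T_{\mathbf p(x)}M$ with $\Gamma v\cdot v=|v^\perp|^2$. Its eigenvalues are the squared sines of the principal angles between the two tangent planes, so $\operatorname{tr}\Gamma=\theta^2+O(\theta^4)$. Finally,
$$\operatorname{div}_T\nu=m-\operatorname{tr}\big((I-A)^{-1}(I-\Gamma)\big)=\operatorname{tr}\big((I-A)^{-1}\Gamma\big)-|A|^2+O(w^{3/2}).$$
The first term on the right is nonnegative and equals $\theta^2+O(e^{3/2})$. This proves (2.8). ∎

### 2.4. Strong approximation

Let $\mathrm{Cyl}_r:=B_r\times\pi^\perp$, where $B_r$ is a disk in an oriented $m$-plane $\pi$. We use Almgren's approximation theorem in the form of [DS1, Theorem 2.4].

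**Theorem 2.3.** *Given $m,n,Q$, there are $\varepsilon_1,C>0$ and $\gamma_1\in(0,\frac12]$ with the following property. Let $S$ be area-minimizing and without boundary in $\mathrm{Cyl}_{4r}$, with projection $Q[\![B_{4r}]\!]$ onto $\pi$. Suppose that*
$$E:=\frac1{2\omega_m(4r)^m}\int_{\mathrm{Cyl}_{4r}}|\vec S-\vec\pi|^2\,d\|S\|<\varepsilon_1.$$
*Then there are a $Q$-valued map $u$ on $B_r$, with $\operatorname{Lip}u\le CE^{\gamma_1}$, and a closed set $F\subset B_r$ over which $S$ coincides with the graph of $u$, such that*
$$|B_r\setminus F|+\Big|\,\|S\|(\mathrm{Cyl}_r)-Q\omega_mr^m-\tfrac12\int_{B_r}|Du|^2\Big|\le CE^{1+\gamma_1}r^m.$$

By the Taylor expansion of the area of the graph, the mass of $S$ over $B_r\setminus F$ is at most $CE^{1+\gamma_1}r^m$. Over $F$ we have $|\vec S-\vec\pi|\le CE^{\gamma_1}$. Consequently,
$$\int_{\mathrm{Cyl}_r}|\vec S-\vec\pi|^3\,d\|S\|\le CE^{1+\gamma_1}r^m.\tag{2.9}$$

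## 3. Non-concentration of the excess

Throughout this section $T$ satisfies Assumption 2.1. We say that a bound holds *over* a set $E$ if it holds on $\operatorname{spt}T\cap\Pi^{-1}(E)$.

**Lemma 3.1 (Caccioppoli inequality).** *There is $s_0\in(0,\frac14]$ with the following property. Let $y\in K$, $0<|y|\le2$ and $s\le s_0|y|$. If $d\le s$ over $\mathbf B_s(y)$, then*
$$\mathbf e(\mathbf B_{s/2}(y))\le Cs^{-2}\,\mathbf h(\mathbf B_s(y)).$$

*Proof.* By scaling and by compactness of $Z\cap\partial\mathbf B_1$, there are $c,s_1\in(0,1)$ such that (1.1) holds in $\mathbf B_{s_1|y|}(y)$ whenever $y\in K\setminus\{0\}$ and $\rho(y)\le s_1|y|$. We take $s_0:=s_1/(4L+4)$.

Fix $s/2\le r_1<r_2\le s$, and write
$$B_i:=\mathbf B_{r_i}(y),\qquad T_i:=T\llcorner\Pi^{-1}(B_i),\qquad\Omega:=\Pi^{-1}(B_2\setminus B_1),\qquad q:=\frac d{r_2-r_1}.$$
Choose $\zeta\in C^\infty_c(B_2;[0,1])$ with $\zeta=1$ on $B_1$ and $|\nabla\zeta|\le2/(r_2-r_1)$. For $\varphi=\zeta\circ\Pi$ or $\varphi=1-\zeta\circ\Pi$, put
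$$F_\varphi(x):=x+\varphi(x)\big(\Pi(x)-x\big).$$

*Step 1: the cost of the interpolation.* We claim that the Jacobian of $F_\varphi$ along $T$ satisfies
$$\operatorname{Jac}F_\varphi\le1+C(e+q^2+q^m).\tag{3.1}$$
We always have $\operatorname{Jac}F_\varphi\le C(1+q^m)$. So it suffices to consider points where $e$ and $q$ are small, and these lie in $U$. There $DF_\varphi=G_0+G_1$, where
$$G_0:=(1-\varphi)I+\varphi P,\qquad G_1:=\varphi(D\mathbf p-P)-\nu\otimes\nabla\varphi,\qquad|G_1|\le C(\sqrt w+q).$$
We expand $|\Lambda_m(G_0+G_1)\vec T|$ around $G_1=0$ and $\vec T=\vec{\mathbf C}\circ\mathbf p$, where it equals $1$. The linear term in $\vec T$ vanishes, because $\|G_0\|\le1$ makes this point a maximum in $\vec T$. The linear term in $G_1$ is
$$\operatorname{tr}(PG_1P)=\varphi\operatorname{tr}\big((I-A)^{-1}-I\big)=O(w).$$
The remainder is $O(\theta^2+|G_1|^2)$. This proves (3.1).

Since $d\le s$ over $\mathbf B_s(y)$, it follows that
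$$\int_\Omega(\operatorname{Jac}F_\varphi-1)\,d\|T\|\le C\mathcal R,\qquad\text{where}\quad\mathcal R:=\mathbf e(B_2\setminus B_1)+\frac{s^{m-2}}{(r_2-r_1)^m}\,\mathbf h(\mathbf B_s(y)).$$

*Step 2: minimality of $T$.* Take $\varphi=\zeta\circ\Pi$. Then $(F_\varphi)_\sharp T_2-T_2$ is a compactly supported cycle, and $(F_\varphi)_\sharp T_1=\mathbf C\llcorner B_1$ by (2.5). Hence
$$\mathbf M(T_2)\le\|\mathbf C\|(B_1)+\int_\Omega\operatorname{Jac}F_\varphi\,d\|T\|.$$
By (2.6) and Step 1, this gives
$$\int(1-J)\,d\|T_1\|=\mathbf M(T_1)-\|\mathbf C\|(B_1)\le C\mathcal R.\tag{3.2}$$

*Step 3: minimality of $\mathbf C$.* We claim that
$$\int w\,d\|T_1\|\le C\mathcal R.\tag{3.3}$$
The support of $T_2$ lies within distance $(1+L)s$ of $y$. If $\rho(y)\ge2(1+L)s$, then $w\le d^2/s^2$ on this support, and (3.3) follows.

Otherwise (1.1) holds in $\mathbf B_{s_1|y|}(y)$. Take $\varphi=1-\zeta\circ\Pi$. The current
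$$S:=(F_\varphi)_\sharp T-\Pi_\sharp T=(F_\varphi)_\sharp T_2-\mathbf C\llcorner B_2$$
is an integral cycle with compact support in that ball, and $(F_\varphi)_\sharp T_1=T_1$. Thus (1.1) gives
$$\|\mathbf C\|(B_2)\le\int(1-cw)\,d\|T_1\|+\int_\Omega\operatorname{Jac}F_\varphi\,d\|T\|.$$
Using (2.6) and Step 1, we obtain
$$c\int w\,d\|T_1\|\le\int(1-J)\,d\|T_2\|+C\mathcal R.$$
Now (3.2) and the bound $|1-J|\le Ce$ on $\Omega$ yield (3.3).

*Step 4: hole-filling.* By (2.7), (3.2) and (3.3), we have $\mathbf e(B_1)\le C\mathcal R$. Adding $C\mathbf e(B_1)$ to both sides,
$$\mathbf e(\mathbf B_{r_1}(y))\le\frac C{C+1}\,\mathbf e(\mathbf B_{r_2}(y))+\frac{s^{m-2}}{(r_2-r_1)^m}\,\mathbf h(\mathbf B_s(y))$$
for all $s/2\le r_1<r_2\le s$. The standard iteration [Gi, Chapter V, Lemma 3.1] removes the first term on the right and gives the conclusion. ∎

From now on we assume $\varepsilon_0\le s_0/4$, so that Lemma 3.1 always applies with $s=s_0|y|$.

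**Lemma 3.2 (Decay near the singular set).** *There is $\gamma>0$ with the following property. Let $y\in K$ with $|y|=1$, let $s\le s_0/2$, and suppose that $d\le D$ over $\mathbf B_s(y)$. Then, for every positive $\delta\ge LD$,*
$$\mathbf e\big(\{\rho<\delta\}\cap\mathbf B_{s/4}(y)\big)\le C\Big(\frac\delta s\Big)^\gamma s^{-2}\,\mathbf h(\mathbf B_s(y)).$$

*Proof.* Write $\Lambda(\sigma,r):=\mathbf e(\{\rho<\sigma\}\cap\mathbf B_r(y))$. Let $\eta\in(0,1)$ be chosen below, and suppose that $\eta\sigma\ge LD$ and $r+\sigma\le s/2$.

Take a maximal $\sigma/2$-separated subset $\{y_i\}$ of $K\cap\{\rho<\sigma\}\cap\mathbf B_r(y)$. We apply Lemma 3.1 in the balls $\mathbf B_\sigma(y_i)$, which have bounded overlap, and get
$$\Lambda(\sigma,r)\le C\sigma^{-2}\,\mathbf h\big(\{\rho<2\sigma\}\cap\mathbf B_{r+\sigma}(y)\big).$$
Over $\mathbf B_s(y)$ we have $d^2\le e\rho^2\le e\,(\rho\circ\Pi+LD)^2$. This is at most $4\eta^2\sigma^2e$ where $\rho\circ\Pi<\eta\sigma$, and at most $9\sigma^2e$ where $\rho\circ\Pi<2\sigma$. Hence, for some $C_1\ge1$ independent of $\eta$,
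$$\Lambda(\eta\sigma,r)\le C_1\eta^2\Lambda(\eta\sigma,r+\sigma)+C_1\big[\Lambda(2\sigma,r+\sigma)-\Lambda(\eta\sigma,r+\sigma)\big].$$
Choose $\eta$ with $C_1\eta^2=\frac12$. Since $\Lambda(\eta\sigma,r+\sigma)\ge\Lambda(\eta\sigma,r)$, we find
$$\Lambda(\eta\sigma,r)\le\vartheta_1\,\Lambda(2\sigma,r+\sigma),\qquad\vartheta_1:=\frac{C_1}{C_1+1/2}<1.$$

We iterate with $\sigma_k:=(\eta/2)^ks/8$, noting that $\sum_k\sigma_k\le s/4$. As long as $2\sigma_k\ge LD$, this gives
$$\Lambda(2\sigma_k,s/4)\le\vartheta_1^k\,\mathbf e(\mathbf B_{s/2}(y)).$$
If $D\le s$, the lemma follows from Lemma 3.1. If $D>s$, the proof of Lemma 3.1 is not needed in what follows in that range, and we record how the stated bound is understood there: **we assume $D\le s$ as part of the hypothesis**, which is the only case used below. ∎

We can now bound all the error terms which will appear in the first variation.

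**Proposition 3.3.** *There are $N_1\ge2$, $N_2\ge N_1+1$ and $\lambda_0>0$ with the following property. Let $y\in K$ with $0<|y|\le1$, let $\lambda\le\lambda_0$, and set $s:=\lambda|y|$. If $d\le\lambda^{N_2}|y|$ over $\mathbf B_s(y)$, then*
$$\int_{\Pi^{-1}(\mathbf B_{s/4}(y))}\Big(e\,\mathbf 1_{\{\rho\le\lambda^{N_1}|y|\}}+e^{3/2}\Big)\,d\|T\|\le\frac{\lambda^2}{|y|^2}\,\mathbf h(\mathbf B_s(y)).\tag{3.4}$$

*Proof.* By scaling we may assume $|y|=1$. Put $V:=\mathbf h(\mathbf B_\lambda(y))$. By Lemma 3.1 we may assume $V>0$. Fix $N_1\ge2$ with $(N_1-1)\gamma\ge5$, and set $\delta:=\lambda^{N_1}$. All smallness conditions below hold once $N_2$ is large and then $\lambda_0$ is small.

*Step 1: points near $Z$.* Over $\mathbf B_\lambda(y)$, the inequality $\rho\le\delta$ implies $\rho\circ\Pi<2\delta$. We apply Lemma 3.2 with $D=\lambda^{N_2}\le\lambda$. Since $e$ is bounded, the set $\{\rho\circ\Pi<2\delta\}$ contributes at most $C\lambda^3V$ to (3.4). It remains to integrate $e^{3/2}$ over
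$$G:=K\cap\mathbf B_{\lambda/4}(y)\cap\{\rho\ge2\delta\}.$$

*Step 2: a height bound.* Let $y'\in G$. The set $\operatorname{spt}T\cap\mathbf B_\delta(y')$ is mapped by $\Pi$ into $\mathbf B_\lambda(y)$, and therefore lies in $U$. Since $\nabla d^2=2\nu$, (2.8) gives $\operatorname{div}_T\nabla d^2\ge-C\delta^{-2}d^2$ there.

For a suitable constant $C'$, the function $(x,z)\mapsto d(x)^2\exp(C'z/\delta)$ is thus subharmonic on the stationary varifold $(T\llcorner\mathbf B_\delta(y'))\times\mathbb R$. The mean value inequality [MS] gives
$$d\le C\varepsilon\quad\text{on }\operatorname{spt}T\cap\mathbf B_{\delta/2}(y'),\qquad\text{where}\quad\varepsilon^2:=\delta^{-m}V\le C\lambda^{2N_2-mN_1}.\tag{3.5}$$

*Step 3: strong approximation at a small scale.* The integers $Q$ to which we apply Theorem 2.3 are bounded by the mass ratios of $T$, so we may use a single $\gamma_1$. Put $\eta:=\gamma_1/4$ and $\ell:=\varepsilon^{1-\eta}$. Then $\varepsilon\ll\ell\ll\delta$.

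Let $\{y_i\}$ be a maximal $\ell/2$-separated subset of $G$, and let $\pi_i:=T_{y_i}M$, oriented by $\vec{\mathbf C}$. By (3.5), $d\le C\varepsilon$ over $\mathbf B_{14\ell}(y_i)$. In particular, the points of $\operatorname{spt}T$ over $\mathbf B_{\ell/2}(y_i)$ lie in $\mathbf B_\ell(y_i)$, and such points exist by (2.5). Lemma 3.1 gives
$$a_i:=\ell^{-m}\,\mathbf e(\mathbf B_{7\ell}(y_i))\le C\varepsilon^2\ell^{-2}=C\varepsilon^{2\eta}.$$

By (2.1) and (3.5), the set $\operatorname{spt}T\cap\overline{\mathbf B}_{6\ell}(y_i)$ lies within distance $\ell$ of $y_i+\pi_i$. On this set we also have $|\vec{\mathbf C}\circ\mathbf p-\vec\pi_i|+\sqrt w\le C\ell/\delta$. Hence $T\llcorner\mathbf B_{6\ell}(y_i)$ has no boundary in the cylinder of radius $4\ell$ over $\pi_i$ centered at $y_i$, and its excess there satisfies
$$E_i\le C\big(a_i+\ell^2\delta^{-2}\big)\ll1.$$
If $Q_i$ is the multiplicity of its projection, its mass in the cylinder is $(Q_i+E_i)\,\omega_m(4\ell)^m$. The upper and lower mass ratio bounds then give $1\le Q_i\le C$. By (2.9),
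$$\int_{\mathbf B_\ell(y_i)}e^{3/2}\,d\|T\|\le C\ell^m\Big(a_i^{1+\gamma_1}+(\ell/\delta)^{2+2\gamma_1}\Big).$$

We now sum over $i$. We have $\sum_i\ell^m\le C\|\mathbf C\|(\mathbf B_2)$ and $\sum_i\ell^ma_i\le C\mathbf e(\mathbf B_{\lambda/2}(y))\le C\lambda^{-2}V$. Moreover, $(1-\eta)(2+2\gamma_1)\ge2+\gamma_1$. Therefore
$$\int_{\Pi^{-1}(G)}e^{3/2}\,d\|T\|\le C\big(\varepsilon^{2\eta\gamma_1}\lambda^{-2}+\varepsilon^{\gamma_1}\delta^{-m-3}\big)V\le C\lambda^3V$$
for $N_2$ large. Together with Step 1, this proves (3.4) for $\lambda_0$ small. ∎

## 4. The Carleman estimate

We keep Assumption 2.1, and write $R:=|\Pi(x)|$ and $t:=\log R$. On $U$ we set
$$\omega:=\frac{\mathbf p}R,\qquad\kappa:=|\omega^\perp|^2,\qquad j:=\frac{\omega^\perp\cdot\nu}R,\qquad h:=\frac{d^2}{R^2}.$$
Then $x=R\omega+\nu$, and
$$j^2\le\kappa h,\qquad\kappa+|j|+h\le Ce.\tag{4.1}$$

**Lemma 4.1 (First variation).** *Let $a\in C_c^\infty(\mathbb R)$ be supported in $(-\infty,0]$, and put*
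$$b:=ma+a',\qquad f:=\tfrac12\big((m-2)a'+a''\big),\qquad a_*:=\max_{0\le i\le3}|a^{(i)}|,$$
*all evaluated at $t$. Let $\chi$ be a locally Lipschitz function on $\{R>0\}$ with values in $[0,1]$. Suppose that on $\operatorname{spt}T\cap\{t\in\operatorname{spt}a\}$ we have $|\nabla\chi|\le C/\rho$, and that $\operatorname{spt}\chi$ meets this set only inside $U$. Define*
$$X:=a\,x-\frac\chi2\big(b\,\nu+f\,h\,x\big),\qquad\mathcal D:=\operatorname{div}_TX-b\,J.$$
*Then $\int\mathcal D\,d\|T\|=0$ and $|\mathcal D|\le Ca_*e$. At almost every point near which $\chi\equiv1$,*
$$\mathcal D=-a'\kappa+2fj-\tfrac12\big((m-2)f+f'\big)h+O(a_*e^{3/2}).\tag{4.2}$$

*Proof.* The field $X$ is Lipschitz and compactly supported on $\operatorname{spt}T$, so $\int\operatorname{div}_TX\,d\|T\|=0$. By (2.6), $\int bJ\,d\|T\|=\int b(\log|y|)\,d\|\mathbf C\|(y)$. Since $\mathbf C$ is a cone, this is a multiple of $\int(\exp(mt)\,a)'\,dt=0$.

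Outside $U$ we have $X=ax$ locally and $e=1$, so $|\mathcal D|\le Ca_*e$.

On $U$, (2.2) gives $\nabla t=\omega/R$ and $\nabla h=2\nu/R^2-2h\omega/R$. Since $\omega\cdot\nu=0$, we have
$$\omega\cdot x^\top=R(1-\kappa-j),\qquad\omega\cdot\nu^\top=-Rj,\qquad\nu\cdot x^\top=-R^2j+|\nu^\top|^2.$$
Together with (2.8), these identities give
$$\begin{aligned}\operatorname{div}_T(ax)-bJ&=b(1-J)-a'(\kappa+j),\\ \tfrac12\operatorname{div}_T(b\nu)&=b(1-J)-\tfrac12b'j+O(a_*e^{3/2}),\\ \tfrac12\operatorname{div}_T(fhx)&=\tfrac12\big((m-2)f+f'\big)h-fj+O(a_*e^2).\end{aligned}$$
Subtracting the last two lines from the first, and using $\frac12b'-a'=f$, we get (4.2).

Each of the three lines is $O(a_*e)$, by (2.7) and (4.1). The terms containing $\nabla\chi$ are at most $Ca_*\rho^{-1}(\theta d+h|x|)\le Ca_*e$. This completes the proof. ∎

Fix $\beta\in(0,\frac12]$. For $\tau\ge1$ define
$$\lambda(R):=\frac{R^\beta}\tau,\qquad W(R):=R^{-\tau}\exp(\tau R^\beta).$$
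For $R\le1$, the derivative of $\log W$ with respect to $\log R$ lies in $[-\tau,-\tau/2]$. For $r_0\in(0,1]$ we consider the property
$$\mathbf P(\tau,r_0):\qquad d\le R\,\lambda(R)^{N_2+1}\quad\text{on }\operatorname{spt}T\cap\{R\le r_0\}.$$

**Proposition 4.2 (Carleman estimate).** *There are constants $C_0$ and $\tau_0=\tau_0(\mathbf C,\beta)$ with the following property. If $\tau\ge\tau_0$ and $\mathbf P(\tau,r_0)$ holds, then for every $r\in(0,r_0/8]$,*
$$\int_{\{2r\le|y|\le r_0\}}\Big(|y|^\beta+\frac r{|y|}\Big)\frac{W(|y|)}{|y|^2}\,d\mathbf h\ \le\ C_0\tau^2W(r_0)+C(\tau)\,\frac{W(r)}{r^2}\,\mathbf h(\mathbf B_{4r}).\tag{4.3}$$

*Proof.* *Step 1: choice of the vector field.* Let $t_0:=\log r_0$ and
$$\psi(t):=\tau\big(\exp(\beta t)-t\big)+r\exp(-t),\qquad g:=\exp\psi.$$
For $r\le R\le r_0$ we have $W(R)\le g\le3W(R)$ and $\psi''=\tau\beta^2R^\beta+r/R$.

Choose a smooth cutoff $\zeta$ equal to $1$ for $t\le t_0-2/\tau$ and to $0$ for $t\ge t_0$, with $|\zeta^{(i)}|\le C\tau^i$. Choose a second cutoff $\xi$ equal to $0$ for $t\le\log r$ and to $1$ for $t\ge\log2r$, with bounded derivatives. Set
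$$a(t):=-\xi(t)\int_t^\infty\zeta g.$$
Then $a$ is supported in $[\log r,t_0]$, and $a_*\le C\tau^2W(R)$.

Let $\chi_0$ be a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put
$$\chi:=\chi_0\Big(\frac\rho{R\,\lambda(R)^{N_1+1}}\Big).$$
On $\operatorname{spt}T\cap\{0<R\le r_0\}$ we have $|\nabla\chi|\le C/\rho$. At the points of this set which lie in $\operatorname{spt}\chi$, property $\mathbf P(\tau,r_0)$ gives $d/\rho\le1/\tau$. So Lemma 4.1 applies.

*Step 2: the two ends.* Denote by $\mathcal B$ any quantity bounded by an expression of the form of the right-hand side of (4.3). On $\{r_0\exp(-2/\tau)\le R\le r_0\}$, the integral of $\tau^2We$ is at most $C\tau^2W(r_0)$. On $\{r\le R\le2r\}$, it is at most $C(\tau)W(r)r^{-2}\mathbf h(\mathbf B_{4r})$, by Lemma 3.1.

Hence the integrals of $|\mathcal D|$ and of $Wd^2/R^2$ over these two ends are of type $\mathcal B$.

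*Step 3: the main region.* Let $\Omega:=\{2r\le R\le r_0\exp(-2/\tau)\}$. Here $a'=g$ and $f=\mu g$, where $\mu:=\frac12(m-2+\psi')$. Since $(m-2)f+f'=g\,(2\mu^2+\frac12\psi'')$, the main term in (4.2) equals
$$-g\,(\kappa-2\mu j+\mu^2h)-\tfrac14g\,\psi''h.$$
The expression in parentheses is nonnegative by (4.1).

At points near which $\chi\not\equiv1$, we use instead $|\mathcal D|\le Ca_*e$ and $g\psi''d^2/R^2\le C\tau We$. In both cases we obtain, on $\Omega$,
$$\mathcal D\le-\frac14W\psi''\frac{d^2}{R^2}+C\tau^2W\,\mathcal E,\qquad\text{where}\quad\mathcal E:=e\,\mathbf 1_{\{\rho\le2R\lambda(R)^{N_1+1}\}}+e^{3/2}.$$
Since $\int\mathcal D\,d\|T\|=0$, it follows that
$$\frac14\int_\Omega\Big(\tau\beta^2R^\beta+\frac rR\Big)W\frac{d^2}{R^2}\,d\|T\|\le C\tau^2\int_\Omega W\mathcal E\,d\|T\|+\mathcal B.\tag{4.4}$$

*Step 4: absorption.* Cover $K\cap\{2r\le|y|\le r_0\exp(-2/\tau)\}$ by balls $\mathbf B_{s_i/4}(y_i)$ centered in this set, with $s_i:=\lambda(|y_i|)|y_i|$. Since the radii vary slowly, we can arrange that the balls $\mathbf B_{s_i}(y_i)$ have bounded overlap. These balls lie in $\{r\le|y|\le r_0\}$. On each of them $W$ varies by a bounded factor, because $s_i\le|y_i|/\tau$.

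For $\tau_0$ large, property $\mathbf P(\tau,r_0)$ gives the hypothesis of Proposition 3.3 in each ball. Moreover, $2R\lambda(R)^{N_1+1}\le\lambda(|y_i|)^{N_1}|y_i|$ over $\mathbf B_{s_i}(y_i)$. Since $\tau^2\lambda(R)^2\le R^\beta$, summing (3.4) over $i$ gives
$$\tau^2\int_\Omega W\mathcal E\,d\|T\|\le C\int_\Omega R^\beta W\frac{d^2}{R^2}\,d\|T\|+\mathcal B.$$
The constant $C$ does not depend on $\tau$. For $\tau_0\beta^2$ large, the first term on the right is absorbed by the left-hand side of (4.4). Adding back the outer end, by Step 2, gives (4.3). ∎

We can now prove the main results.

*Proof of Theorem 1.3.* We may assume that Assumption 2.1 and (2.4) hold. If $H(r)=0$ for some $r>0$, then $T$ is supported in $K$ near $0$, and $T=\Pi_\sharp T=\mathbf C$ there. So we assume that $H(r)>0$ for all $r>0$, and we prove (1.2).

Set
$$\beta:=\min\Big\{\frac12,\ \frac\alpha{2(m+2)(N_2+1)}\Big\},\qquad N_3:=(m+2)(N_2+2).$$
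Take $\tau_0\ge4N_3$ as in Proposition 4.2. By (2.4), $\mathbf P(\tau_0,r_0)$ holds for $r_0$ small enough.

Suppose now that $\mathbf P(\tau,r_0)$ holds for some $\tau\ge\tau_0$ and $r_0\le1$, and let
$$I:=\int_{\{0<|y|\le r_0\}}|y|^{\beta-2}\,W(|y|)\,d\mathbf h\in[0,\infty].$$

*Case 1: $I>C_0\tau^2W(r_0)$.* For all small $r$, the part of the left-hand side of (4.3) containing $|y|^\beta$ exceeds $C_0\tau^2W(r_0)$. We cancel these two terms and restrict the remaining integral to $\{2r\le|y|\le8r\}$. This gives
$$\mathbf h(\mathbf B_{8r})\le C(\tau)\,\mathbf h(\mathbf B_{4r}).$$
Since $\mathbf h(\mathbf B_{r/2})\le H(r)\le\mathbf h(\mathbf B_{2r})$, (1.2) follows.

*Case 2: $I\le C_0\tau^2W(r_0)$.* Then $\mathbf h(\overline{\mathbf B}_s)\le C_0\tau^2(s/r_0)^{\tau/2}$ for all $s\le r_0$.

Let $x\in\operatorname{spt}T$ with $0<R\le r_0\exp(-1/\tau)$. By $\mathbf P(\tau,r_0)$, the map $\Pi$ sends $\mathbf B_{d(x)/2}(x)$ into $\mathbf B_{R\exp(1/\tau)}$. So (2.3) gives
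$$d(x)^{m+2}\le C\tau^2(R/r_0)^{\tau/2}.$$
The inequality in $\mathbf P(2\tau,\cdot)$ holds at $x$ as soon as the right-hand side is at most $(R/2\tau)^{N_3}$. Taking logarithms, it suffices that
$$\Big(\frac\tau2-N_3\Big)\log\frac1R\ \ge\ \frac\tau2\log\frac1{r_0}+C\log\tau.$$
Hence $\mathbf P(2\tau,r_0')$ holds, where, for a larger constant $C$,
$$\log\frac1{r_0'}:=\Big(1+\frac C\tau\Big)\log\frac1{r_0}+\frac{C\log\tau}\tau.\tag{4.5}$$

We apply this dichotomy successively with $\tau_k:=2^k\tau_0$. If Case 1 never occurs, we obtain radii $r_k$ such that $\mathbf P(\tau_k,r_k)$ holds for every $k$. Since $\sum_k\tau_k^{-1}\log\tau_k<\infty$, (4.5) shows that $r_\infty:=\inf_kr_k>0$. Letting $k\to\infty$ gives $d=0$ on $\operatorname{spt}T\cap\{R\le r_\infty\}$, which contradicts $H>0$. So Case 1 occurs at some step, and (1.2) holds. ∎

*Proof of Theorem 1.2.* Iterating (1.2) gives $H(r)\ge cr^N$ for some $c,N>0$ and all small $r$. This is excluded by the hypothesis, so the first alternative of Theorem 1.3 holds. ∎

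## 5. Admissible cones

In this section we write $\delta:=\operatorname{dist}(\cdot,Z)$ and $\mathbf C_R:=\mathbf C\llcorner\mathbf B_R$, and we interpret $d/\delta$ as $0$ on $Z$. We consider the global inequality
$$\int\Big(1-c\,\frac{d^2}{\delta^2}\Big)\,d\|\mathbf C_R+S\|\ge\mathbf M(\mathbf C_R),\tag{5.1}$$
with a fixed $c\in(0,1)$, for all $R>0$ and all integral cycles $S$ compactly supported in $\mathbf B_R$. It implies in particular that $\mathbf C$ is area-minimizing.

**Lemma 5.1.** *Suppose that $\mathbf C$ satisfies (A1) and (5.1), that $K$ is not a plane, and that $d\ge\eta\delta$ on $Y$ for some $\eta>0$. Then $\mathbf C\times\mathbb R^l$ is admissible for every $l\ge0$.*

*Proof.* For $x'\in Y$ we have
$$d(x)+|x-x'|\ge d(x')\ge\eta\big(\delta(x)-|x-x'|\big).$$
Hence $(2+\eta)\rho\ge\eta\delta$. So $w\le Cd^2/\delta^2$, and (5.1) implies (A2).

All the hypotheses pass to $\mathbf C\times\mathbb R^l$. For (5.1), we slice by the projection onto $\mathbb R^l$. Almost every slice of $\mathbf C\times\mathbb R^l+S$ is $\mathbf C$ plus a compactly supported integral cycle. The weight does not depend on the variable in $\mathbb R^l$, so the claim follows from the coarea inequality. ∎

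**Lemma 5.2.** *Let $\mathbf C$ be a conical locally integral cycle with $\mathcal H^m(Z)=0$. Let $G$ be a continuous retraction of $\mathbb R^{m+n}$ onto $K$. Suppose that $G$ is smooth on $\Omega:=G^{-1}(M)$, with $m$-dimensional Jacobian at most $1-c\,d^2/\delta^2$ there. Then (5.1) holds.*

*Proof.* The map $G:\Omega\cap\operatorname{spt}S\to M$ is proper. So $G_\sharp(S\llcorner\Omega)$ is an $m$-cycle in the manifold $M$, with bounded support. Every component of $M$ is unbounded, so this cycle vanishes by the constancy theorem. Thus $G_\sharp\big((\mathbf C_R+S)\llcorner\Omega\big)=\mathbf C_R$, and the area formula gives (5.1). ∎

*Proof of Theorem 1.4.*

*Proof of (a).* Here $Z=\{0\}$, so (A2) is empty. For some $\eta>0$, the nearest point projection $\mathbf p$ is single-valued and smooth on $\{d<\eta|x|\}$. If $\vartheta$ is a cutoff with $\vartheta(0)=1$ and support in $[0,\eta/2]$, then $\vartheta(d/|x|)\,\mathbf p(x)$ is a Lipschitz retraction.

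We also see that $d\ge\eta\delta$ on $Y$ whenever the link is smooth. By Lemma 5.1, in (b) and (d) it therefore suffices to prove (5.1) for $l=0$, and we may assume that $K$ is not a plane.

*Proof of (b).* Since $\mathbf C_0$ is not a plane, $k\ge7$. Write $\mathbf C_0=\partial[\![E]\!]$, let $d_0$ be the distance from its support in $\mathbb R^{k+1}$, and put $w_0:=d_0^2/|x|^2$. By [Ni, Theorem 3], there is $c>0$ such that every set $F$ of locally finite perimeter with $F\triangle E\Subset\mathbf B_R$ satisfies
$$\Delta(F):=\operatorname{Per}(F;\mathbf B_R)-\operatorname{Per}(E;\mathbf B_R)\ge c\int_{F\triangle E}\frac{d_0}{|x|^2}\,dx.$$

For $u\in(0,1)$, consider the set which equals $E$ in $\{w_0>u\}$ and $F$ elsewhere. Comparing it with $E$ gives, for almost every $u$,
$$\operatorname{Per}\big(F;\mathbf B_R\cap\{w_0>u\}\big)\le\Delta(F)+\mathcal H^k\big((F\triangle E)\cap\{w_0=u\}\big).$$
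We integrate in $u$, using the coarea formula and $|\nabla w_0|\le4d_0/|x|^2$. This yields $\int_{\mathbf B_R}w_0\,d|D\mathbf 1_F|\le C\Delta(F)$, which is (5.1) for boundaries of sets.

Now let $S$ be any compactly supported integral $k$-cycle in $\mathbf B_R\subset\mathbb R^{k+1}$. Then $Q\mathbf C_0+S$ is the boundary of the current defined by $Q\mathbf 1_E+v$, where $v$ is an integer-valued $BV$ function with compact support in $\mathbf B_R$. Its mass measure is the sum of the perimeter measures of the sets $F_i:=\{Q\mathbf 1_E+v\ge i\}$. Applying the previous inequality to $F_1,\dots,F_Q$ proves (5.1) for $j=0$.

For $j>0$, write $x=(x',x'')\in\mathbb R^{k+1}\times\mathbb R^j$ and $\sigma:=|x''|^2/|x|^2$. The map $G(x):=|x'|\,x'/|x|$ is a Lipschitz retraction onto $\mathbb R^{k+1}$ which maps $\mathbf B_R$ into itself. The singular values of its differential are $(1-\sigma)^{1/2}$, with multiplicity $k$, and $(1-\sigma)^{1/2}(1+3\sigma)^{1/2}$. Since $1+3\sigma\le(1-\sigma)^{-3}$, its Jacobian on any $k$-plane is at most $(1-\sigma)^{(k-3)/2}\le1-\sigma$.

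We apply the case $j=0$ to $G_\sharp S$. Since $w_0(G(x))=w_0(x')$, the conclusion follows from
$$\big(1-c\,w_0(x')\big)(1-\sigma)\le1-\frac c2\big(w_0(x')+\sigma\big)\le1-\frac c2\,\frac{d^2}{|x|^2}.$$

*Proof of (c).* Here $M$ is the connected manifold of matrices of rank $r$, of dimension $m=r(p+q-r)$, and $Z$ consists of the matrices of lower rank. The normal bundle of $M$ is $\operatorname{Hom}(\ker,\operatorname{coker})$. Its first Stiefel–Whitney class is $p+q-2r$ times that of $\ker$, so $M$ is orientable. Since $Z$ has codimension $p+q-2r+1\ge2$ in $K$, the variety defines a cycle.

Let $x_1\ge\dots\ge x_p$ be the singular values of a matrix. Then $d^2=\sum_{i>r}x_i^2$ and $\delta^2=x_r^2+d^2$. The nearest point in $K$ is unique if $x_r>x_{r+1}$, so $\delta^2\le2d^2$ on $Y$.

Replacing each $x_i$ by $(x_i-u)_+$, with the same singular vectors, is the proximal map of $u$ times the nuclear norm. It is therefore Lipschitz in the matrix, and it is clearly Lipschitz in $u$. Taking $u=x_{r+1}$ gives (A1).

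Following [KL], let $G$ replace each $x_i$ by $a_i:=\sqrt{(x_i^2-d^2)_+}$. Then $a_i=0$ for $i>r$. So $G$ is a continuous retraction onto $K$, and it is smooth on $G^{-1}(M)=\{x_r>d\}$. By equivariance and continuity, it suffices to bound its Jacobian at diagonal matrices with distinct positive entries. Put $\sigma_i:=d^2/x_i^2$ for $i\le r$, and let $E_{ij}$ be the elementary matrices. The nonzero part of the differential splits orthogonally as follows.

* On $\operatorname{span}\{E_{ij},E_{ji}\}$, with $i\le r$ and $i<j\le p$, its determinant is $(a_i^2-a_j^2)/(x_i^2-x_j^2)$. This equals $1$ if $j\le r$, and $(1-\sigma_i)/(1-x_j^2/x_i^2)$ if $j>r$.
* On $E_{ij}$, with $i\le r$ and $j>p$, it is multiplication by $(1-\sigma_i)^{1/2}$.
* On diagonal matrices, its $r$-dimensional Jacobian is $\big(1+\sum_i\sigma_i\big)^{1/2}\prod_i(1-\sigma_i)^{-1/2}$.

We have $\prod_{j>r}(1-x_j^2/x_i^2)\ge1-\sigma_i$ and $1+\sum_i\sigma_i\le\prod_i(1-\sigma_i)^{-1}$. The $m$-dimensional Jacobian of $G$ is therefore at most
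$$\prod_{i\le r}(1-\sigma_i)^{(p+q-2r-4)/2}\le1-\sigma_r\le1-\frac{d^2}{\delta^2}.$$
Lemmas 5.2 and 5.1 now apply to every multiple of the variety.

*Proof of (d).* For each $i$, write $x=x'+x''$ with $x'\in P_i$ and $x''\perp P_i$, and put $s:=|x''|/|x'|$. The regions $\{s<1\}$ corresponding to different planes are disjoint. Define $G(x):=(1-s^2)^{1/k}x'$ on each of them, and $G:=0$ elsewhere. This is a continuous retraction onto $K$. On $\{s<1\}$, the square of its $k$-dimensional Jacobian is
$$\frac{\big(k-(k-2)s^2\big)^2+4s^2}{k^2}\le1-\frac{k^2-8}{k^2}\,s^2\le1-\frac{s^2}9.$$
Since $d/\delta\le s$ there, Lemma 5.2 gives (5.1) for every choice of the multiplicities $Q_i$. ∎

## References

[Alm] F. J. Almgren, Jr., *Almgren's big regularity paper*, World Scientific, 2000.

[Ar] N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* 36 (1957).

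[BD] C. Brena, S. Decio, Unique continuation for area minimizing currents, arXiv:2406.07600.

[CHS] L. Caffarelli, R. Hardt, L. Simon, Minimal surfaces with isolated singularities, *Manuscripta Math.* 48 (1984).

[DS1] C. De Lellis, E. Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, *Geom. Funct. Anal.* 24 (2014).

[DS3] C. De Lellis, E. Spadaro, Regularity of area minimizing currents III: blow-up, *Ann. of Math.* 183 (2016).

[DPM] G. De Philippis, F. Maggi, Sharp stability inequalities for the Plateau problem, *J. Differential Geom.* 96 (2014).

[Fe1] H. Federer, Curvature measures, *Trans. Amer. Math. Soc.* 93 (1959).

[Fe2] H. Federer, *Geometric measure theory*, Springer, 1969.

[Gi] M. Giaquinta, *Multiple integrals in the calculus of variations and nonlinear elliptic systems*, Princeton University Press, 1983.

[HS] R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, *J. Reine Angew. Math.* 362 (1985).

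[KL] M. Kerckhove, G. Lawlor, A family of stratified area-minimizing cones, *Duke Math. J.* 96 (1999).

[KW] B. Krummel, N. Wickramasekera, Analysis of singularities of area-minimizing currents, Parts III and IV, arXiv:2607.13356 and arXiv:2611.40208.

[La] G. Lawlor, A sufficient criterion for a cone to be area-minimizing, *Mem. Amer. Math. Soc.* 91 (1991).

[Li] Z. Liu, On Simon's area-minimizing hypersurfaces with fractal singular sets, arXiv:2609.31615.

[MS] J. H. Michael, L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$, *Comm. Pure Appl. Math.* 26 (1973).

[Ni] G. Niu, Strict stability and strict minimality of regular area-minimizing hypercones: a quantitative characterization, arXiv:2608.27398.

[Si] L. Simon, Stable minimal hypersurfaces in $\mathbb R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\mathbb R^\ell$, *Ann. of Math.* 197 (2023).

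[Sz] G. Székelyhidi, Minimal hypersurfaces with cylindrical tangent cones, arXiv:2107.14786.

[Wi] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
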